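# The noncototients have positive lower density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a positive proportion of the positive integers are not of the form $n-\varphi(n)$. This answers a question of Erdős and of Browkin and Schinzel. The same holds inside every arithmetic progression that contains an even number.

## 1. Introduction

Put $f(n)=n-\varphi(n)$, where $\varphi$ is Euler's function. A positive integer that is not a value of $f$ is called a *noncototient*.

**Previous results.** Sierpiński asked in 1959 whether there are infinitely many noncototients. In 1973 Erdős [E] proved that $\sigma(n)-n$ omits a set of positive lower density, and left open the corresponding problem for $f$. Browkin and Schinzel [BS] proved that $2^k\cdot509203$ is a noncototient for every $k\ge1$, and asked whether the noncototients have positive lower density. Flammenkamp and Luca [FL] found further families of this kind.

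These results give $\gg\log x$ noncototients up to $x$. The strongest bound I know to have been stated is $(\frac12+o(1))x/\log x$, in a preprint of Banks and Luca [BL], who also ask for $\gg x$. Computations [PY] and heuristics [PP] suggest a positive density. See also [Gu, B36] and [Bl].

**Theorem.** *Let $Q\ge1$ and let $c$ be an even integer. The noncototients congruent to $c$ modulo $Q$ have positive lower density. In particular, there is an absolute constant $c_0>0$ such that, for all large $x$,*
$$\#\{m\le x:\ m\ne n-\varphi(n)\text{ for every }n\}\ \ge\ c_0x .$$

The parity condition is necessary. Indeed $f(pq)=p+q-1$ for distinct primes $p,q$, and almost all even numbers are sums of two distinct primes. We do not compute $c_0$, and we do not prove that the density exists.

**Method.** We use the idea by which Ghidelli [Gh] found long gaps between values of diagonal forms. One finds congruence conditions that each lower the mean number of representations slightly, accumulates these small savings until the mean is below 1, and concludes by double counting. Related arguments appear in [E] and [Be].

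For $f$, fixed moduli are not enough. Requiring $m$ to be divisible by many small primes lowers the mean of $\#f^{-1}(m)$ to $1+O(\varepsilon)$, but no fixed progression has mean below 1. We therefore apply the idea a second time, with moduli as large as a small power of $x$.

The identity
$$f(aq)=f(a)q+\varphi(a)\qquad(q\text{ prime},\ q\nmid a)\tag{1}$$
singles out a sifted subset $E_a$ of the class $\varphi(a)$ modulo $f(a)$. Generic integers already give $E_a$ almost one preimage per element, and the integers $aq$ give it a surplus. The complement of $E_a$ is correspondingly short of preimages. Summed over $a$, these savings amount to a constant independent of $\varepsilon$, which takes the mean below 1.

The classes $\mathcal C_d$ below and the treatment of common divisors in Lemma 6(c) are adapted from Luca and Pomerance [LP]; see also [GIL]. Comparing first moments under a sieve weight is in the spirit of [GPY].

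## 2. Notation and standard tools

The letters $\ell,p,q,r$ denote primes. We write $P^+(n)$ for the largest prime factor of $n$, $\tau$ for the divisor function, and $\log_k$ for the $k$-fold iterated logarithm. If $f(n)$ is positive and even, then $n$ is even. Every even $n$ satisfies $n/2\le f(n)<n$.

Besides the prime number theorem and the theorems of Mertens and Siegel–Walfisz, we use the following results.

**(S1) Upper bound sieve** [HR, Theorem 2.2]. Let $2\le z\le X$. From at most $X$ consecutive integers remove $\omega_\ell\le\min(3,\ell-1)$ residue classes modulo each prime $\ell\le z$. Then $\ll X\prod_{\ell\le z}(1-\omega_\ell/\ell)$ integers remain.

**(S2) Fundamental lemma** (a weak form of [IK, Lemma 6.3]). Let $\mathcal P$ be a set of odd primes up to $z$, and let $g$ be multiplicative with $0\le g(\ell)\le1/(\ell-1)$. Suppose that a finite sequence of integers has $g(e)X+\theta_e$ terms divisible by $e$, for each squarefree $e$ composed of primes of $\mathcal P$. For $u\ge10$, the number of terms divisible by no prime of $\mathcal P$ is
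$$(1+O(u^{-3}))X\prod_{\ell\in\mathcal P}(1-g(\ell))+O\Big(\sum_{e\le z^u}|\theta_e|\Big).$$

**(S3) Brun–Titchmarsh** [IK, Theorem 6.6], after partial summation. For $R\ge2$, $v\le R^{3/4}$, any $j$, and large $x$,
$$\sum_{\substack{R<p\le R^2\\p\equiv j\ (v)}}\frac1p\ll\frac1{\varphi(v)},\qquad \sum_{\substack{p\le x\\p\equiv1\ (\ell)}}\frac1p\ll\frac{\log_2x}{\ell}.$$

**(S4) Bombieri–Vinogradov.** Put $\Delta(X;v)=\max_{t\le X}\max_{(j,v)=1}|\pi(t;v,j)-\pi(t)/\varphi(v)|$. Then
$$\sum_{v\le X^{1/3}}\tau(v)\Delta(X;v)\ll X(\log X)^{-10}.$$
This follows from the usual form [D, Chapter 28] by Cauchy–Schwarz and the bound $\Delta(X;v)\ll X/v$.

**(S5) Smooth numbers** [T, Chapter III.5]. For $t\ge w\ge2$, the number of $n\le t$ with no prime factor above $w$ is
$$\Psi(t,w)=t\rho(\log t/\log w)+O(t/\log w).$$
Dickman's function $\rho$ is Lipschitz and satisfies $\rho(u)\le1/\Gamma(u+1)$.

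## 3. Small primes

Let $x$ be large and put
$$y=\frac{\log_2x}{(\log_3x)^2},\qquad P=\prod_{\ell\le y}\ell,\qquad V=\frac{\varphi(P)}P\asymp\frac1{\log y},\qquad R_0=\exp\sqrt{\log x}.$$
Note that $P=(\log x)^{o(1)}$. For an even positive integer $d\le\sqrt y$ put
$$\mathcal C=\mathcal C_d=\{dn:\ n\ge1,\ (n,P)=1\},\qquad \delta=V/d,\qquad N=\delta x,\qquad L=\delta\log x,$$
and write $\mathcal C(t)=\mathcal C\cap[1,t]$. The Theorem will follow from the next statement.

**Proposition 1.** *There are absolute constants $\varepsilon,\kappa>0$ with the following property. If $x$ is large, $d\le\sqrt y$ is even and $\varphi(d)/d\le\varepsilon$, then $\mathcal C_d(x)$ contains at least $\kappa N$ noncototients.*

All estimates below, including the $o(\cdot)$ terms as $x\to\infty$, are uniform in $d$.

The set $\mathcal C$ consists of the positive integers in $\varphi(P)$ residue classes modulo $dP$. Hence $|\mathcal C(t)|=\delta t+O(P)$. For fixed $\alpha>0$ and for $R\ge y$, partial summation and Mertens' theorem give
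$$\sum_{n\in\mathcal C(x^\alpha)}\frac1n\sim\alpha L,\qquad \sum_{\substack{n\in\mathcal C\\P^+(n)\le R}}\frac1n\ll\delta\log R.\tag{2}$$
Moreover,
$$\text{if }dP\mid\varphi(n),\text{ then }\quad n\in\mathcal C\iff f(n)\in\mathcal C.\tag{3}$$

**Lemma 2.** *Uniformly for $R_0\le t\le2x$, only $o(\delta t)$ integers $n\le t$ have $dP\nmid\varphi(n)$.*

*Proof.* Each prime power $v$ exactly dividing $dP$ is at most $\max(y,d^2)=y$. If $v\nmid\varphi(n)$, then $n$ has no prime factor $\equiv1\pmod v$. By Siegel–Walfisz, the primes $p\le t$ in this class have reciprocal sum at least $\log_2x/(4y)$. By (S1), the number of exceptions is
$$\ll yt\exp(-\tfrac14(\log_3x)^2)=o(t/y),$$
and $\delta\gg1/y$. ∎

Let $\mathcal N=\{n:\ f(n)\in\mathcal C(x)\}$.

**Lemma 3.** *If $\varphi(d)/d\le\varepsilon\le\frac12$, then $|\mathcal N|\le(1+2\varepsilon+o(1))N$.*

*Proof.* Every $n\in\mathcal N$ is even, so $n\le2x$. By Lemma 2 and (3), all but $o(N)$ of these $n$ lie in $\mathcal C$. For those, $\varphi(n)/n\le\varphi(d)/d\le\varepsilon$. Hence $n\le x/(1-\varepsilon)\le(1+2\varepsilon)x$. ∎

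## 4. Regular integers and good pairs

For an integer $j\ne0$ put
$$H(j)=\sum_{\ell\mid j,\ \ell>y}\frac1\ell.$$
Call $n\in\mathcal C(x)$ *regular* if it satisfies the following conditions.

- **(R1)** $P^+(n)>R_0$ and $dP\mid\varphi(n)$.
- **(R2)** No prime $\ell>y$ divides both $n$ and $\varphi(n)$.
- **(R3)** $H(n\varphi(n))\le1$.
- **(R4)** $H(f(n))\le y^{-1/2}$.

Condition (R2) implies that $n/d$ is squarefree. It also implies that
$$\text{for }k\mid n,\text{ no prime }\ell>y\text{ divides two of }k,\ \varphi(k),\ f(k).\tag{4}$$

For regular $n$ write $f(n)=dA_n$. By (3) and (4), $A_n$ is an integer coprime to $Pn\varphi(n)$. Also $A_n>1$, since $n>R_0$.

Call a pair $(a,b)$ of regular integers *good* if $A_a$, $A_b$ and $\varphi(a)-\varphi(b)$ are pairwise coprime and $H(\varphi(a)-\varphi(b))\le2$. The coprimality forces $\varphi(a)\ne\varphi(b)$.

**Lemma 4.**

(i) *The irregular $n\in\mathcal C(x)$ satisfy $\sum1/n=o(L)$.*

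(ii) *The pairs of regular integers that are not good satisfy $\sum1/(ab)=o(L^2)$.*

*Proof.* The failures of (R1) contribute $o(L)$, by (2), Lemma 2 and partial summation.

Put $Y=\log_2x\,(\log_3x)^2$, so that $\sum_{y<\ell\le Y}1/\ell=o(1)$. If $(v,P)=1$, the multiples of $v$ in $\mathcal C(x)$ have reciprocal sum $\ll L/v$. Thus the $n$ with a prime factor in $(y,Y]$ contribute $o(L)$. The primes in $(y,Y]$ also contribute only $o(1)$ to any value of $H$.

Now let $\ell>Y$. If $\ell\mid\varphi(n)$, then $n$ is divisible by $\ell^2$ or by a prime $\equiv1\pmod\ell$. So (S3) gives
$$\sum_{\substack{n\in\mathcal C(x)\\ \ell\mid(n,\varphi(n))}}\frac1n\ll\frac{L\log_2x}{\ell^2},\qquad \frac1\ell\sum_{\substack{n\in\mathcal C(x)\\ \ell\mid n\varphi(n)}}\frac1n\ll\frac{L\log_2x}{\ell^2}.$$
Summed over $\ell>Y$, both bounds are $o(L)$. This handles (R2) and, by Markov's inequality, (R3).

Let $\mathcal S$ be the set of $n\in\mathcal C(x)$ satisfying (R1) and (R2). We claim that, for $\ell>y$ and $\ell\nmid j$,
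$$\sum_{\substack{n\in\mathcal S\\ \ell\mid f(n)(\varphi(n)-j)}}\frac1n\ll\frac L\ell+R_0^{-1/3}.\tag{5}$$
Write $n=kr$ with $r=P^+(n)$, so that $k\in\mathcal C$ and $r\nmid k$. The divisibility condition becomes
$$(f(k)r+\varphi(k))\,(\varphi(k)(r-1)-j)\equiv0\pmod\ell.$$
As a polynomial in $r$, the first factor is nonzero modulo $\ell$ by (4). The second is nonzero because $\ell\nmid j$. So for each $k$, the prime $r$ lies in at most two classes modulo $\ell$.

If $\ell\le R_0^{1/2}$, split the range of $r$ into intervals $(R,R^2]$ with $R=R_0^{2^i}\le x$. By (2) and (S3), each interval contributes $\ll\delta(\log R)/\ell$. The total is $\ll L/\ell$. If $\ell>R_0^{1/2}$, summing over all integers in the two classes gives
$$\ll(\log x)\Big(\frac1{R_0}+\frac{\log x}\ell\Big)\ll R_0^{-1/3}.$$
This proves (5).

Multiplying (5), with $j=1$, by $1/\ell$ and summing over $y<\ell\le x$ gives $\sum_{n\in\mathcal S}H(f(n))/n\ll L/y$. Markov's inequality now handles (R4), and (i) follows.

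For (ii), fix a regular $a$ and take $j=\varphi(a)$. Sum (5) over the primes $\ell\mid A_a$. This shows that the regular $b$ for which $A_a$ is not coprime to $A_b(\varphi(a)-\varphi(b))$ have reciprocal sum
$$\ll Ly^{-1/2}+R_0^{-1/3}\log x=o(L).$$

For the remaining $b$ we have $0<|\varphi(a)-\varphi(b)|\le x$. The primes dividing $\varphi(a)$ contribute at most 1 to $H(\varphi(a)-\varphi(b))$. By (5), the contribution of the other primes, summed over $b$ with weight $1/b$, is $\ll L/y$. So the $b$ with $H(\varphi(a)-\varphi(b))>2$ have reciprocal sum $o(L)$.

Sum over $a$ with weight $1/a$. Exchanging the roles of $a$ and $b$ handles the remaining coprimality condition. ∎

## 5. A family of large moduli

Let $u\ge10$ be a large constant, to be chosen in Section 7. From now on $x$ is large in terms of $u$, and $o(\cdot)$ refers to fixed $u$. Implied constants are absolute unless they carry the subscript $u$. Put
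$$z=x^{1/(10u^2)},\qquad K=x^{1/(40u^3)},\qquad \mathfrak s(j)=\prod_{\substack{y<\ell\le z\\ \ell\mid j}}\Big(1+\frac1\ell\Big).$$
Then $K^{40}\le z$. Also $\mathfrak s(j)\ll\log x$ for every $j$, including $j=0$.

**Lemma 5.** *Let $K\le R\le x$ and $h\le R^{1/2}$, with $(h,P)=1$ and $H(h)\le1$. Let $G\in\mathbb Z[X]$ be nonzero, of degree at most 2, with coefficients at most $x$ in absolute value. Suppose that the gcd $g$ of its coefficients satisfies $H(g)\le1$. Then, for every $j$,*
$$\sum_{\substack{R<p\le R^2\\p\equiv j\ (h)}}\frac{\mathfrak s(G(p))}p\ll\frac1h.$$

*Proof.* The zeros of $G$ contribute $\ll(\log x)/R\ll1/h$.

If $G(p)\ne0$, then $\mathfrak s(G(p))\ll\sum1/e$, where $e$ runs over the squarefree divisors of $G(p)$ coprime to $Pgh$. The terms with $e>R^{1/4}$ total at most $\tau(|G(p)|)R^{-1/4}\le1$, so they are dominated by the term $e=1$.

For each $e\le R^{1/4}$, the prime $p$ lies in at most $\tau(e)$ classes modulo $he$. By (S3) the sum is
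$$\ll\frac1{\varphi(h)}\sum_e\frac{\tau(e)}{e\varphi(e)}\ll\frac1h.\qquad∎$$

Let $\mathcal A_0$ be the set of regular integers of the form
$$a=krp,\qquad k\in\mathcal C,\quad k\le K<r\le K^2,\quad K^{18}<p\le K^{36}.$$
This factorization is unique, and $a<x^{1/u^3}\le z$.

For $a,a'\in\mathcal A_0$ put $h(a,a')=\gcd(A_a,A_{a'})$. Write $a\sim a'$ if $a\ne a'$ and $h(a,a')\mid\varphi(a)-\varphi(a')$.

**Lemma 6.** *There is a set $\mathcal A\subseteq\mathcal A_0$ with the following properties.*

(a) $\displaystyle\sum_{a\in\mathcal A}\frac1a\asymp_uL$.

(b) *The function $f$ takes each value at most $(\log x)^6$ times on $\mathcal A$.*

(c) $\displaystyle\sum_{\substack{a,a'\in\mathcal A\\a\sim a'}}\frac{h(a,a')\,\mathfrak s(\varphi(a)-\varphi(a'))}{aa'}\ll L^2$.

*Proof.* Write $a=sp$ with $s=kr\le K^3$, and similarly $a'=s'p'$ with $s'=k'r'$. The variables $s,s',k$ range over values arising from elements of $\mathcal A_0$.

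*Parts (a) and (b).* By (2), Mertens' theorem and Lemma 4(i),
$$\sum_{a\in\mathcal A_0}\frac1a=(1+o(1))\frac{(\log2)^2L}{40u^3}.$$
Let $\operatorname{mult}(a)$ be the number of $a'\in\mathcal A_0$ with $f(a')=f(a)$.

Fix $s,s'$ and put $g=\gcd(f(s),f(s'))$. A common value
$$v=f(s)p+\varphi(s)=f(s')p'+\varphi(s')$$
determines $p$ and $p'$. It satisfies $K^{18}<v\le a$, and it lies in one class modulo $f(s)f(s')/g\le K^6$. Its existence forces $g\mid\varphi(s)-\varphi(s')$, and hence $g\mid s-s'$. By the symmetry between $s$ and $s'$,
$$\sum_{a\in\mathcal A_0}\frac{\operatorname{mult}(a)}a\ll\log x\sum_s\frac1s\sum_{g\mid f(s)}\ \sum_{\substack{s'\ge s\\s'\equiv s\ (g)}}\frac g{s'}\ll(\log x)^2\sum_s\frac{\tau(f(s))}s.$$

Since $f(s)<r^2$, the number $\tau(f(s))$ is at most twice the number of $e\le r$ dividing $f(k)r+\varphi(k)$. By (4), $\gcd(f(k),\varphi(k))=\gcd(k,\varphi(k))$ divides $d$. So for given $k$ and $e$, the prime $r\ge e$ lies in at most $d$ classes modulo $e$. Therefore
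$$\sum_s\frac{\tau(f(s))}s\ll\sum_{k\le x}\frac1k\sum_{e\le x}\frac{d\log x}e\ll d(\log x)^3.$$

It follows that the $a$ with $\operatorname{mult}(a)>(\log x)^6$ have reciprocal sum $\ll d/\log x=o(L)$. Deleting them gives a set $\mathcal A$ satisfying (a) and (b).

*Part (c).* Let $a\sim a'$ and $h=h(a,a')$. Then $a\equiv a'\pmod h$, $(h,Pa)=1$ and $H(h)\le1$.

Since $h\mid f(s)p+\varphi(s)$, property (4) shows that $(f(s),h)=1$. So $s$ and $h$ determine $p$ modulo $h$. Multiplying the same congruence by $s$ gives $af(s)\equiv-s\varphi(s)\pmod h$. The corresponding statements hold for $a'$. Hence $h$ divides
$$D(s,s')=s\varphi(s)f(s')-s'\varphi(s')f(s),\qquad\text{where }|D(s,s')|\le K^9.$$

Suppose first that $D(s,s')=0$. If $r>r'$, then $r$ divides $s$ but none of $s'$, $\varphi(s')$, $f(s)$, which is impossible. By symmetry $r=r'$, and so $hr\mid a-a'$. Taking $a'>a$, we see that these pairs contribute
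$$\ll\log x\sum_a\frac1a\sum_{h\mid f(a)}\ \sum_{1\le i\le x}\frac h{ihr}\le\frac{x^{o(1)}}K=o(1).$$

Suppose now that $D(s,s')\ne0$, so that $h\le K^9$. Fix $s,s',h$ and $p'$, and sum over $p$ using Lemma 5 with $R=K^{18}$ and
$$G(X)=\varphi(s)(X-1)-\varphi(a').$$
The gcd of the coefficients divides $\varphi(a')$, so the lemma applies by (R3). This gives a factor $O(1/h)$. Summing $1/p'$ by (S3) gives another factor $O(1/h)$. So these pairs contribute
$$\ll\sum_{\substack{s,s'\\D(s,s')\ne0}}\frac1{ss'}\sum_{\substack{h\mid D(s,s')\\(h,P)=1}}\frac1h\ll\sum_{s,s'}\frac{\mathfrak s(D(s,s'))}{ss'}.\tag{6}$$

For fixed $k$ and $s'$ we have $D(kr,s')=G_1(r)$, where
$$G_1(X)=k\varphi(k)f(s')X(X-1)-s'\varphi(s')(f(k)X+\varphi(k)).$$
Here $G_1(0)=-s'\varphi(s')\varphi(k)$ and $G_1(1)=-s'\varphi(s')k$. By (4), every prime $\ell>y$ dividing all the coefficients must divide $s'\varphi(s')$. By (R3), Lemma 5 applies with $h=1$ and $R=K$. Thus (6) is $\ll\sum_{k,s'}1/(ks')\ll L^2$. ∎

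## 6. Sets with a surplus of preimages

For $a\in\mathcal A$, let $E_a$ be the set of $m\in\mathcal C(x)$ such that

- $m\equiv\varphi(a)\pmod{A_a}$, and
- $m\not\equiv\varphi(a)\pmod\ell$ for every prime $\ell\in(y,z]$ not dividing $A_a$.

Put
$$U=\prod_{y<\ell\le z}\Big(1-\frac1\ell\Big),\qquad\lambda_a=\frac U{A_a},\qquad\lambda=\sum_{a\in\mathcal A}\lambda_a.$$
Mertens' theorem gives $UV=(10\exp(-\gamma)+o(1))u^2/\log x$, where $10\exp(-\gamma)=5.61\ldots$. Since $a/2\le dA_a\le a$, this and Lemma 6(a) give
$$\frac{5u^2}{aL}\le\lambda_a\le\frac{12u^2}{aL},\qquad\lambda\asymp_u1.\tag{7}$$

If $b$ is regular, $q>P^+(b)$ and $bq\le x$, then $bq\in\mathcal N$ by (3). We use two families of such products.

The *special* products form the set
$$\mathcal D=\{aq:\ a\in\mathcal A,\ \sqrt x<q\le x/a\}.$$
By (1), $f(aq)-\varphi(a)=dA_aq$. Since $q>z$, we have $f(aq)\in E_a$.

The *generic* products are the $bq$ with $b\in\mathcal B$ and $q\in I_b$, where
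$$\mathcal B=\{b\text{ regular}:\ x^{1/u^3}<b\le x^{1-1/u}\},$$
$$I_b=\{q\text{ prime}:\ \max(P^+(b),x^{1/u})<q\le x/b\}.$$

In both families $q$ is the largest prime factor, and $\mathcal A\cap\mathcal B=\emptyset$. So all these products are distinct elements of $\mathcal N$.

For $(a,b)\in\mathcal A\times\mathcal B$, put $F_{a,b}=\{q\in I_b:\ f(bq)\in E_a\}$ if the pair is good, and $F_{a,b}=\emptyset$ otherwise. Define
$$S_0=\sum_a|E_a|,\qquad S_1=\sum_{a,b}|F_{a,b}|,\qquad S_2=\sum_b\sum_{a<a'}|F_{a,b}\cap F_{a',b}|.$$

**Lemma 7.** *The following estimates hold.*

(i) $S_0\le(1+O(u^{-3}))\lambda N$.

(ii) $|\mathcal D|\ge\lambda N/(13u^2)$.

(iii) $S_1\ge(1-O(u^{-3}))\lambda N$.

(iv) $S_2\ll_uN$.

*Proof of (i).* Apply (S2) to the numbers $m-\varphi(a)$ with $m\in\mathcal C(x)$ and $m\equiv\varphi(a)\pmod{A_a}$. Sieve by the primes in $(y,z]$ not dividing $A_a$. By the Chinese remainder theorem we may take $X=N/A_a$, $g(e)=1/e$ and $\theta_e=O(P)$.

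By (R4), the product over the sieving primes is $(1+o(1))U$. The remainder $O(Pz^u)$ is $o(\lambda_aN)$. Summing over $a$ gives (i).

*Proof of (ii).* By the prime number theorem and (7),
$$|\mathcal D|\ge(1-o(1))\sum_a\frac x{a\log x}=(1-o(1))\sum_a\frac N{aL}\ge\frac{\lambda N}{13u^2}.$$

*Proof of (iii).* We first show that
$$\sum_{b\in\mathcal B}|I_b|\ge(1-O(u^{-3}))N.\tag{8}$$
By (S5), the number of $n\in\mathcal C(x)$ with $P^+(n)\le x^{1/u}$ is
$$\sum_{e\mid P}\mu(e)\Psi\Big(\frac x{de},x^{1/u}\Big)=\sum_{e\mid P}\mu(e)\frac x{de}\Big(\rho(u)+O_u\Big(\frac{\log_2x}{\log x}\Big)\Big)=(\rho(u)+o(1))N.$$
Write every other $n\in\mathcal C(x)$ as $bq$ with $q=P^+(n)>x^{1/u}$. Then $b\in\mathcal C(x^{1-1/u})$, and $n$ is generic unless one of the following holds.

- $q\mid b$. This accounts for $O(x^{1-1/u})$ integers.
- $b\le x^{1/u^3}$. By (2), this accounts for $\ll(x/\log x)u^{-3}L=u^{-3}N$ integers.
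- $b$ is irregular. By Lemma 4(i), this accounts for $o(N)$ integers.

This proves (8).

Now let $(a,b)$ be good and put $j=\varphi(a)-\varphi(b)$. By (1),
$$f(bq)-\varphi(a)=dA_bq-j.$$
A prime $\ell\in(y,z]$ dividing $A_bj$ divides exactly one of $A_b$ and $j$. As $q>z$, it never divides $dA_bq-j$. So we need only sieve by the set $\mathcal P$ of primes in $(y,z]$ not dividing $A_aA_bj$.

For squarefree $e$ composed of primes of $\mathcal P$, the condition $A_ae\mid dA_bq-j$ puts $q$ in one reduced class modulo $A_ae$. Apply (S2) to those numbers $dA_bq-j$, $q\in I_b$, that are divisible by $A_a$, with
$$X=\frac{|I_b|}{\varphi(A_a)},\qquad g(e)=\frac1{\varphi(e)},\qquad|\theta_e|\le2\Delta(x/b;A_ae).$$
Since $\prod_{\ell\in\mathcal P}(1-\frac1{\ell-1})\ge(1-o(1))U$, we obtain
$$|F_{a,b}|\ge(1-O(u^{-3}))\lambda_a|I_b|-O\Big(\sum_{e\le z^u}\Delta(x/b;A_ae)\Big).\tag{9}$$

The moduli $v=A_ae$ are at most $z^{u+1}\le(x/b)^{1/3}$. By Lemma 6(b), each arises from at most $\tau(v)(\log x)^6$ pairs $(a,e)$. By (S4), the remainders in (9) therefore total
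$$\ll_u\sum_{b\le x}\frac{x}{b(\log x)^4}=o(N).$$

Finally, $\lambda_a|I_b|\ll_uN/(abL^2)$. By Lemma 4(ii), the pairs that are not good contribute $o(N)$ to $\sum_{a,b}\lambda_a|I_b|$. Summing (9) over the good pairs, and using (8) and $\lambda\gg_u1$, gives (iii).

*Proof of (iv).* Suppose that $a\ne a'$ and $F_{a,b}\cap F_{a',b}\ne\emptyset$. Then both $(a,b)$ and $(a',b)$ are good. Also $E_a\cap E_{a'}\ne\emptyset$, so $a\sim a'$. Put
$$W=\frac{A_aA_{a'}}{h(a,a')},\qquad j=\varphi(a)-\varphi(b),\qquad j'=\varphi(a')-\varphi(b).$$
The primes $q$ in the intersection lie in one class modulo $W$. Here $(W,P)=1$ and $x/(bW)\ge z$.

These $q$ avoid the class $0$ modulo every $\ell\le z$. If $y<\ell\le z$ and $\ell\nmid WA_bjj'$, they also avoid the nonzero classes $j/f(b)$ and $j'/f(b)$. These two classes are distinct unless $\ell\mid\varphi(a)-\varphi(a')$.

We have $H(WA_bjj')\le7$. Applying (S1) along the progression modulo $W$, and then (7), gives
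$$|F_{a,b}\cap F_{a',b}|\ll\frac x{bW}VU^3\,\mathfrak s(\varphi(a)-\varphi(a'))\ll_u\frac N{bL}\cdot\frac{h(a,a')\,\mathfrak s(\varphi(a)-\varphi(a'))}{aa'L^2}.$$
Summing by means of (2) and Lemma 6(c) proves (iv). ∎

## 7. Double counting

**Proof of Proposition 1.** By Lemma 7,
$$|\mathcal D|+S_1-S_0\ge\Big(\frac1{13u^2}-O(u^{-3})\Big)\lambda N,$$
with an absolute implied constant. Fix $u$ so large that the bracket is positive. Then there are absolute constants $0<c_1<1<c_2$ such that, for all large $x$ and all even $d\le\sqrt y$,
$$|\mathcal D|+S_1-S_0\ge c_1N,\qquad S_2\le c_2N.\tag{10}$$
Put $\eta=c_1/(2c_2)$ and $\varepsilon=c_1^2/(16c_2)$, and assume that $\varphi(d)/d\le\varepsilon$.

For $m\in\mathcal C(x)$ let
$$\nu(m)=\#\{a\in\mathcal A:\ m\in E_a\},\qquad w(m)=(1-\eta)^{\nu(m)}.$$
The quantity $w(m)(1-\#f^{-1}(m))$ is at most 1 if $m$ is a noncototient, and at most 0 otherwise. So the number $Z$ of noncototients in $\mathcal C(x)$ satisfies
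$$Z\ge|\mathcal C(x)|-|\mathcal N|-\sum_{m\in\mathcal C(x)}(1-w(m))+\sum_{n\in\mathcal N}(1-w(f(n))).\tag{11}$$

For every integer $i\ge0$ we have
$$\eta i-\eta^2\binom i2\le1-(1-\eta)^i\le\eta i.$$
Hence the first sum in (11) is at most $\eta S_0$.

All terms of the second sum are nonnegative, and each special product contributes at least $\eta$. For a generic product $bq$, let $i$ be the number of $a$ with $q\in F_{a,b}$. Then $\nu(f(bq))\ge i$, so $bq$ contributes at least $\eta i-\eta^2\binom i2$. The second sum is therefore at least $\eta|\mathcal D|+\eta S_1-\eta^2S_2$.

By Lemma 3 and (10),
$$Z\ge(-2\varepsilon+c_1\eta-c_2\eta^2-o(1))N=(2\varepsilon-o(1))N.$$
The proposition follows with $\kappa=\varepsilon$. ∎

**Proof of the Theorem.** Replacing $Q$ by $2Q$, we may assume that $Q$ is even. Choose a squarefree $M$ coprime to $Q$ such that $\varphi(M)/M\le\varepsilon$ and $M$ has a prime factor in every reduced class modulo $Q$. This is possible by Dirichlet's theorem and the divergence of $\sum1/\ell$.

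The positive integers $d$ with $d\equiv c\pmod Q$ and $M\mid d$ form one class modulo $QM$. Each of them is even and has $\varphi(d)/d\le\varepsilon$. The sets $\mathcal C_d$ with $d\le\sqrt y$ are pairwise disjoint. By Proposition 1, their union over these $d$ contains at least
$$\kappa Vx\sum_{\substack{d\le\sqrt y,\ M\mid d\\d\equiv c\ (Q)}}\frac1d\ \gg\ \frac x{QM}$$
noncototients $m\le x$, for all large $x$. This already proves that the noncototients have positive lower density.

It remains to move them into the class $c$ modulo $Q$. Each such $m$ equals $dm'$ with $(m',P)=1$, and hence $(m',Q)=1$ once $x$ is large. So some prime $\ell\mid M$ satisfies $\ell m'\equiv1\pmod Q$. By the pigeonhole principle, one prime $\ell$ serves for $\gg_{Q,M}x$ of the $m$. For these $m$ we have
$$\ell m\equiv c\pmod Q,\qquad\ell^2\mid\ell m.$$

Suppose that $\ell m=f(n)$. Then $n$ is even, so $n\le2\ell x$. If $\ell^2\mid\varphi(n)$, then $\ell^2\mid n$. This gives $f(n)=\ell f(n/\ell)$ and so $m=f(n/\ell)$, which is impossible.

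Hence $\ell^2\nmid\varphi(n)$, and $n$ has no prime factor $\equiv1\pmod{\ell^2}$. The primes in this class have divergent reciprocal sum, so by (S1) there are only $o(x)$ such $n\le2\ell x$.

Thus all but $o(x)$ of the numbers $\ell m$ are noncototients. For every large $x$, the class $c$ modulo $Q$ therefore contains $\gg_{Q,M}x$ noncototients up to $Mx$. ∎
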